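\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainlemma}{Main Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Multimodal maps with non-integer critical orders]{Monotonicity of entropy and Thurston rigidity for multimodal maps with non-integer critical orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove Milnor's monotonicity conjecture for interval maps with any number of turning points whose orders are arbitrary real numbers $\ge 80$: in the natural analogue of the space of real polynomials, the level sets of topological entropy are connected. For the same orders we prove Thurston rigidity and positively oriented transversality, with no restriction on the combinatorics. These maps do not extend to holomorphic branched coverings, and our main tool is a substitute for the Teichm\"uller norm which their pullback operators contract. We also show that rigidity fails for orders close to $1$.
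\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Transversality and monotonicity theorems for interval maps are usually proved by extending the maps to holomorphic branched coverings. There is no such extension near a critical point of non-integer order. Levin, Shen and van Strien \cite{LSvS} reduced positively oriented transversality to a bound on the spectrum of a transfer operator. For non-integer orders they obtained this bound for unimodal maps of large order, under a restriction on the combinatorics. In this paper we obtain it for any number of critical points and any combinatorics, and we deduce that isentropes are connected.

A {\em power-law map} is a $C^1$ map $f\colon\R\to\R$ with
$$|f'(x)|=A\prod_{i=1}^m|x-c_i|^{\ell_i-1},\qquad A>0,\quad m\ge1,\quad c_1<\dots<c_m,\quad \ell_i>1 .$$
Its {\em type} consists of the {\em orders} $\ell_i$ and the signs of $f'$ on the components of $\R\setminus\Crit(f)$. Inflection points are allowed. Real polynomials with only real critical points are examples.

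\subsection{Transversality through a contracting norm}
Near a turning point of order $\ell$, the upper half-plane is a sector made of $\ell$ half-planes. A vector field can be pulled back to this sector from the left or from the right, and the two results match when $\ell$ is an even integer. Otherwise one has to interpolate, and this may increase the supremum of the $\db$-derivative. We replace the supremum by a supremum of weighted $L^2$ means. The weights are flexible enough to survive conformal maps and regular enough for the interpolation to {\em decrease} the means. The argument then runs as follows:
$$\text{contraction}\implies\text{transversality and rigidity}\implies\text{connected isentropes}.$$
In Part A we construct the norm and prove the first implication. In Part B we prove the second, first for even integer orders and then by moving the orders. In Part C we show that some lower bound on the orders is needed in Part A.

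\subsection{Monotonicity of entropy}
Let $I=[-1,1]$. Fix $b\ge1$, a sign $\sigma=\pm1$ and real orders $\ell=(\ell_1,\dots,\ell_b)$. Let $\PP_\ell$ be the space, with the $C^1$ topology, of maps
\begin{equation}\label{eq:family}
f(x)=-\sigma+\sigma A\int_{-1}^x\prod_{i=1}^b\sgn(a_i-t)\,|a_i-t|^{\ell_i-1}\,dt,\qquad A\ge0,\quad -1\le a_1\le\dots\le a_b\le1,
\end{equation}
on $I$ such that $f(I)\subset I$ and $f(1)=(-1)^b\sigma$. Write $h(f)$ for the topological entropy of $f|I$.

\begin{theorem}\label{thm:milnor}
Assume that $\ell_i\ge80$ for all $i$. Then for every $h_0\ge 0$ the isentrope $\{f\in\PP_\ell: h(f)=h_0\}$ is connected, and so are the sets $\{h\le h_0\}$ and $\{h\ge h_0\}$.
\end{theorem}

For $\ell=(2,\dots,2)$ this is Milnor's conjecture. It was proved for $b=1$ in the 1980s (see \cite{MT,Ts}), for $b=2$ by Milnor and Tresser \cite{MTr}, and in general by Bruin and van Strien \cite{BvS}. Kozlovski \cite{Ko} gave a shorter proof. For $b=1$ and arbitrary real order, monotonicity is announced in a preprint of Benedicks and Rodrigues \cite{BR}, which we do not use. We know of no earlier result for $b\ge2$ and non-integer orders.

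\subsection{Rigidity and positively oriented transversality}
Let $f,g$ be power-law maps of the same type, with finite forward invariant sets $P_f\supset\Crit(f)$ and $P_g\supset\Crit(g)$. We call them {\em combinatorially equivalent} if an increasing bijection $P_f\to P_g$ conjugates them and matches their critical points.

After an affine conjugacy we may assume $A=1$ and $\sum(\ell_i-1)c_i=0$. The normalised maps $f_w$ of a given type are parametrised by their critical values $w=(w_1,\dots,w_m)$, see Lemma~\ref{lem:sides}. If $f$ is critically finite, each $c_j$ satisfies a shortest relation, either $f^{q_j}(c_j)=c_{\mu(j)}$ or, if there is none of this form, $f^{q_j}(c_j)=f^{l_j}(c_j)$ with $1\le l_j<q_j$. Let $R_j(w)$ be the left side minus the right side for $f_w$, and let $\mathcal R=(R_1,\dots,R_m)$.

\begin{theorem}\label{thm:rigid}
Let $f$ be a critically finite power-law map with all orders $\ge80$.
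\begin{enumerate}
\item Every combinatorial equivalence between $f$ and a power-law map of the same type is the restriction of an affine conjugacy.
\item The critical relations of $f$ unfold transversally, with positive orientation:
$$\frac{\det D\mathcal R}{\prod_{j=1}^m Df^{q_j-1}(f(c_j))}>0 .$$
\end{enumerate}
\end{theorem}

For polynomials, (1) is Thurston's theorem \cite{DH} and (2) is proved in \cite{LSvS}. All power-law maps have negative Schwarzian derivative, so one might expect (1) to hold for all orders. It does not.

\begin{theorem}\label{thm:small}
For every $\ell>1$ sufficiently close to $1$ there are two combinatorially equivalent, critically finite power-law maps which are not affinely conjugate, and all of whose critical points are turning points of order $\ell$.
\end{theorem}

The number $80$ is not optimal, and we do not determine the true threshold. Nor do we treat critical points with different orders on their two sides. Theorem~\ref{thm:milnor} uses quasisymmetric rigidity, but only for polynomials and only in Lemma~\ref{lem:noclosed}.

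\part*{Part A: A contracting norm}

\section{The transfer operator of a power-law map}

A dot denotes the derivative along a one-parameter family.

\subsection{Critical values as coordinates}
We need a uniform version of the classical solution of the Schwarz--Christoffel parameter problem.

\begin{lemma}\label{lem:sides}
Let $e_0,\dots,e_n\ge0$, with $e_i>0$ for $0<i<n$. For $x_0<\dots<x_n$ put
$$\delta_j=x_j-x_{j-1},\qquad L_j=\int_{x_{j-1}}^{x_j}\prod_i|x-x_i|^{e_i}\,dx .$$
Then $(\log\delta_j)\mapsto(\log L_j)$ is a real analytic diffeomorphism of $\R^n$. Its derivative and the inverse of its derivative are bounded, locally uniformly in $(e_i)$. Moreover
$$|\partial\log L_j/\partial e_i|\le C\big(1+\max_k|\log\delta_k|\big),$$
where $C$ depends only on $n$ and an upper bound for the $e_i$.
\end{lemma}

\begin{proof}
Regard $\theta_j=\dot\delta_j/\delta_j$ as a step function on $[x_0,x_n]$, and let $\bar\theta(x,x_i)$ be its mean between $x$ and $x_i$. Let $\langle\cdot\rangle_j$ be the average over the $j$-th gap with respect to the integrand of $L_j$. Its density is at most $C/\delta_j$. Rescaling the gap to $[0,1]$ and differentiating, we get
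\begin{equation}\label{eq:sides}
\frac{\dot L_j}{L_j}=\theta_j+\sum_ie_i\langle\bar\theta(x,x_i)\rangle_j,\qquad
\frac{\partial\log L_j}{\partial e_i}=\langle\log|x-x_i|\rangle_j .
\end{equation}
This gives the upper bounds.

Suppose all $\dot L_j=0$. The points with $e_i>0$ are consecutive. Say there are $r$ of them; the case $r=0$ is trivial. Translate so that the first is at rest. Differentiating under the integral sign shows that $\sum e_i\dot x_i/(x-x_i)$ has a zero in each of the $r-1$ gaps between them. This function has at most $r-1$ poles and vanishes at infinity, so it is zero. Thus these $r$ points are at rest, and then so is any endpoint with $e_i=0$. Hence the derivative is invertible.

We bound the inverse by induction on $n$. Suppose that along a sequence of configurations of total length one, with convergent exponents, $\max|\theta_j|=1$ and all $\dot L_j/L_j\to0$. Pass to a subsequence along which the points and the $\theta_j$ converge. By \eqref{eq:sides}, the limits of the $\theta_j$ on the gaps that do not shrink lie in the kernel for the limit configuration, in which the exponents of merging points are added. So these limits vanish. On a maximal block of shrinking gaps we then have $\bar\theta(x,x_i)\to0$ for each $x_i$ outside the block, and the corresponding factors of the integrand are asymptotically constant. So \eqref{eq:sides} differs by $o(1)$ from the same formula for the block alone. By induction $\theta_j\to0$ on the block too, a contradiction. Hadamard's global inverse function theorem completes the proof.
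\end{proof}

Thus for a given type the critical values may be prescribed freely, subject to the inequalities between consecutive ones, and they determine $f$ up to precomposition with an increasing affine map.

\subsection{The transfer operator}
For a finite set $X\subset\R$ let $E(X)$ be the space $\R^X$ modulo affine functions. Let $Y\supset f(X)\cup f(\Crit(f))$ be finite. Given $v\in\R^Y$, choose a variation $\dot f$ within the type of $f$ such that $\dot f(c_i)=v(f(c_i))$ for all $i$. Define $\hat v\in\R^X$ by
\begin{equation}\label{eq:lift}
\hat v(c_i)=\dot c_i,\qquad \hat v(x)=\frac{v(f(x))-\dot f(x)}{f'(x)}\quad\text{if }f'(x)\ne0 .
\end{equation}
The freedom in the choice of $\dot f$ amounts to adding an arbitrary affine function to $\hat v$. If $v$ is affine, we can take $\dot f=v\circ f$, and then $\hat v=0$. So \eqref{eq:lift} defines a linear map
$$\A\colon E(Y)\to E(X).$$
Modulo affine functions, this is the transfer operator of \cite{LSvS}.

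\subsection{A decomposition of the upper half-plane}
Let $I_0,\dots,I_m$ be the components of $\R\setminus\Crit(f)$, from left to right. Let $F_j$ be the holomorphic extension of $f|I_j$ to the upper half-plane $\HH$, and put $w_i=f(c_i)$. The ratio $(F_{i-1}-w_i)/(F_i-w_i)$ is a constant of modulus one which depends only on the type.

\begin{lemma}\label{lem:tiles}
There are disjoint domains $T_j\subset\HH$, adjacent to $I_j$, such that $F_j$ maps $T_j$ conformally onto the upper or lower half-plane. The rest of $\HH$ consists of disjoint wedges $W_i$ with vertex $c_i$. A branch $\zeta_i$ of $\log(\pm(F_i-w_i))$ maps $\Sigma_i=T_{i-1}\cup W_i\cup T_i$ conformally onto the strip $0<\im\zeta<\ell_i\pi$, and takes $T_i$ and $T_{i-1}$ to the bottom and top substrips of width $\pi$.
\end{lemma}

\begin{proof}
The metric $|F_0'(z)||dz|$ on $\overline\HH$ is flat and complete. The boundary is geodesic except for corners of interior angle $\ell_i\pi>\pi$. Call a geodesic {\em normal} if it starts on the boundary and makes an angle at least $\pi/2$ with it on both sides. Every point lies on a normal geodesic, namely its shortest path to the boundary.

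By Gauss--Bonnet, the exterior angles of a geodesic polygon add up to $2\pi$, and the corners of $\partial\HH$ contribute negatively. So a normal geodesic cannot meet itself or return to the boundary, since that would produce a polygon with at most two convex corners. Nor can two normal geodesics meet in $\HH$: they would bound a bigon, or a polygon with exterior angles adding up to less than $\pi/2+\pi/2+\pi$.

Hence $\HH$ is the disjoint union of Euclidean half-strips over the $I_j$ and infinite Euclidean sectors of angle $(\ell_i-1)\pi$ at the $c_i$. To form $T_j$, add to the half-strip over $I_j$ a quadrant from each adjacent sector.
\end{proof}

\section{The norm and its contraction}

\subsection{Weights and fields}
A {\em weight} on a simply connected domain $D\subsetneq\C$ is an integrable density
$$\omega=e^g|\varphi'|^2,$$
where $\varphi$ is univalent on $D$ and $g$ is $1$-Lipschitz for the hyperbolic metric of $D$ (of curvature $-1$). Regarded as area forms, weights are preserved by conformal and anticonformal maps. By the Schwarz lemma they are also preserved by restriction to simply connected subdomains. If $D$ contains the disk of radius $R$ about $z$, then $|\varphi''/\varphi'|\le4/R$ and $|\nabla g|\le2/R$ at $z$, so
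\begin{equation}\label{eq:koebe}
|\nabla\log\omega(z)|\le10/R .
\end{equation}
In particular, on a compact subset of $\HH$ every weight on $\HH$ is comparable to $\omega(i)$, with uniform constants. For $\mu\in L^\infty(\HH)$ put
$$N(\mu)^2=\sup_\omega\frac{\int_\HH|\mu|^2\omega}{\int_\HH\omega},$$
where the supremum is over all weights on $\HH$.

A {\em field} is a continuous function $V\colon\C\to\C$ with $V(\bar z)=\overline{V(z)}$, $V=o(|z|^2)$ at infinity, and $\db V\in L^\infty$. We recall some standard facts, see \cite{GL}. Every $\mu\in L^\infty(\HH)$ is the $\db$-derivative of a field, which is unique up to affine functions. Fields lie in $W^{1,2}_{\rm loc}$. If $V(0)=V(1)=0$, then
\begin{equation}\label{eq:growth}
|V(z)|\le C\|\db V\|_\infty\,|z|\,(1+|\log|z||).
\end{equation}
If $\lambda\in\R^X$ annihilates affine functions, then
\begin{equation}\label{eq:cauchy}
\sum_{x\in X}\lambda_xV(x)=-\frac2\pi\re\int_\HH q\,\db V,\qquad q(z)=\sum_{x\in X}\frac{\lambda_x}{z-x}=O(z^{-3}).
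\end{equation}
We say that $V$, or $\db V$, {\em represents} the class of $V|X$ in $E(X)$, and we define
$$\|v\|=\inf\{N(\mu):\mu\text{ represents }v\}.$$

\begin{lemma}\label{lem:norm}
This is a norm on $E(X)$, and it depends continuously on $X$.
\end{lemma}

\begin{proof}
If $q=1/((z-x_1)(z-x_2)(z-x_3))$ with distinct real $x_k$, then $|q|=|\varphi'|^2$, where $\varphi$ maps $\HH$ conformally onto a rectangle. So $|q|$ is a weight. By \eqref{eq:cauchy}, the second divided difference of $V$ at $x_1,x_2,x_3$ is at most $N(\db V)\int_\HH|q|$ in absolute value. This shows that $\|\cdot\|$ is a norm. It also shows that suitably normalised fields with $N(\db V)\le1$ are equicontinuous near $X$, which gives continuity in $X$.
\end{proof}

\subsection{Interpolation in a sector}
Let $V$ be a field and $w\in\R$. For $\zeta=s+iy$ put
$$u(\zeta)=\frac{V(w\pm e^\zeta)-V(w)}{\pm e^\zeta},\qquad\mu=\db u .$$
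With $z=w\pm e^\zeta$ we have $\mu(\zeta)=\db V(z)\,\overline{(z-w)}/(z-w)$. Let $u_0(s)$ and $\mu_0(s)=u_0'(s)/2$ be the means of $u$ and $\mu$ over a period in $y$. They are real and do not depend on the choice of sign. Put $\tilde u=u-u_0$ and $\tilde\mu=\mu-\mu_0$. By \eqref{eq:growth} and rescaling, $\tilde u$ is bounded and $u_0=O(1+|s|)$.

\begin{mainlemma}
Let $\ell\ge80$, $S=\{0<y<\ell\pi\}$, $S^-=\{0<y\le\ell\pi/2\}$ and $\Lambda=\{32\pi\le y\le34\pi\}$. There is a continuous function $\hat u$ on $S^-$, equal to $u$ below $\Lambda$ and to $u_0$ above $\Lambda$, such that $\hat u-u_0$ and $\db\hat u$ are bounded and, for every weight $\omega$ on $S$,
\begin{equation}\label{eq:main}
\int_{S^-}|\db\hat u|^2\omega\le N(\db V)^2\int_{S^-}\omega-\frac1{20}\int_\Lambda|\tilde\mu|^2\omega .
\end{equation}
\end{mainlemma}

\begin{proof}
{\bf Step 1: the interpolation.} Let $\eta(y)$ be $1$ below $\Lambda$, $0$ above $\Lambda$, and affine on $\Lambda$. Write $\tilde u=\alpha+i\beta$. On $\Lambda$ define
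$$\hat u=u_0+\eta\,\tilde u+\frac i{2\pi}\int_{32\pi}^y\beta(s,y')\,dy' .$$
The integral vanishes on both edges of $\Lambda$, so $\hat u$ is continuous. It is included in order to make the error of the cut-off purely imaginary. Indeed, since $\eta'=-1/2\pi$,
\begin{equation}\label{eq:muhat}
\db\hat u=(1-\eta)\mu_0+\eta\mu+iG,\qquad G=\frac1{4\pi}\Big(\int_{32\pi}^y\beta_s\,dy'-\alpha\Big).
\end{equation}
The real function $G$ is bounded, because $\beta_s=2\im\mu-\alpha_y$. As $\im\mu=\im\tilde\mu$, convexity gives
\begin{equation}\label{eq:pointwise}
|\db\hat u|^2\le(1-\eta)\mu_0^2+\eta|\mu|^2+2|\tilde\mu||G|+G^2\quad\text{on }\Lambda .
\end{equation}

{\bf Step 2: the weight.} Let $B=\{32\pi\le y\le\ell\pi/2\}$. By \eqref{eq:koebe}, $|\nabla\log\omega|\le10/32\pi<1/10$ on $B$. Put
$$\Omega(s)=\int_{32\pi}^{\ell\pi/2}(1-\eta)\,\omega\,dy .$$
Then $\Omega$ is integrable and $|\Omega'|\le\Omega/10$. Since $\ell\pi/2\ge40\pi$, on $\Lambda$ we have
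\begin{equation}\label{eq:six}
\Omega\ge\Big(\pi e^{-\pi/5}+\int_{2\pi}^{8\pi}e^{-t/10}dt\Big)\,\omega\ge6\,\omega .
\end{equation}

{\bf Step 3: the error.} Write $\|\phi\|_\Omega^2=\int_\Lambda|\phi|^2\Omega$. The Fourier coefficients of $u$ and $\mu$ in $y$ are real and satisfy $u_n'-nu_n=2\mu_n$. For $n\ne0$ the function $u_n$ is bounded, and integration by parts gives
$$4\int\mu_n^2\Omega=\int(u_n'^2+n^2u_n^2)\,\Omega+n\int u_n^2\Omega'\ge\frac9{10}\int(u_n'^2+n^2u_n^2)\,\Omega .$$
Summing over $n\neq 0$, we obtain the Korn-type inequality $\|\nabla\tilde u\|_\Omega^2\le\frac{40}9\|\tilde\mu\|_\Omega^2$. The integral in \eqref{eq:muhat} vanishes at both ends of an interval of length $2\pi$, and $\alpha$ is periodic with mean zero. So by Wirtinger's inequalities
$$\|G\|_\Omega\le\frac{2\|\beta_s\|_\Omega+\|\alpha_y\|_\Omega}{4\pi}\le\frac{\sqrt5}{4\pi}\|\nabla\tilde u\|_\Omega\le0.376\,\|\tilde\mu\|_\Omega .$$
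With \eqref{eq:six} this gives
\begin{equation}\label{eq:error}
\int_\Lambda(2|\tilde\mu||G|+G^2)\,\omega\le\frac{0.9}6\|\tilde\mu\|_\Omega^2 .
\end{equation}

{\bf Step 4: conclusion.} Above $\Lambda$ we have $\db\hat u=\mu_0$. Also $2\pi\mu_0^2$ is the integral of $|\mu|^2-|\tilde\mu|^2$ over a period. Put $\omega^*=\Omega/2\pi+\eta\omega$ on $\Lambda$, so that $\int_\Lambda\omega^*=\int_B\omega$. By \eqref{eq:pointwise}, \eqref{eq:error} and \eqref{eq:six},
$$\int_B|\db\hat u|^2\omega\le\int_\Lambda|\mu|^2\omega^*-\Big(\frac1{2\pi}-0.15\Big)\|\tilde\mu\|_\Omega^2\le\int_\Lambda|\mu|^2\omega^*-\frac1{20}\int_\Lambda|\tilde\mu|^2\omega .$$
By \eqref{eq:six}, $|\nabla\log\omega^*|\le\frac1{10}+\frac16<1$. The hyperbolic density of a strip of width $\pi$ is at least $1$, so $\omega^*$ is a weight on each of the two halves of $\Lambda$. Likewise $\omega$ is a weight on each strip $k\pi<y<(k+1)\pi$ below $\Lambda$. Each of these strips is mapped by $w\pm e^\zeta$ conformally onto the upper or lower half-plane. So on each of them the weighted mean of $|\mu|^2$ is at most $N(\db V)^2$. Adding up gives \eqref{eq:main}.
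\end{proof}

\subsection{The transfer operator is a contraction}

\begin{theorem}\label{thm:contract}
If all orders of $f$ are at least $80$, then $\|\A v\|<\|v\|$ for every non-zero $v\in E(Y)$.
\end{theorem}

\begin{proof}
{\bf Step 1: lifting a field.} Let $V$ represent $v$, and choose $\dot f$ with $\dot w_i=V(w_i)$. On the strip $\zeta_i(\Sigma_i)$ we define a function $\hat u_i$. On the lower half, apply the Main Lemma to
$$u=\frac{V\circ F_i-V(w_i)}{F_i-w_i},$$
regarded as a function of $\zeta_i$. On the upper half, apply the mirror image of the Main Lemma to the same expression with $F_{i-1}$ in place of $F_i$. Both halves equal $u_0$ near the middle line, so they fit together. Put
$$\hat V=\frac{(F_i-w_i)\,\hat u_i\circ\zeta_i-(\dot F_i-\dot w_i)}{F_i'}\quad\text{on }\Sigma_i .$$
This expression does not change when $F_i$ is replaced by $F_{i-1}$. On $T_j$, for $j=i-1,i$, it therefore equals $(V\circ F_j-\dot F_j)/F_j'$. So the definitions on the different $\Sigma_i$ agree.

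We have $\hat V=O(|z|\log|z|)$ at infinity, and $\hat V(z)\to\dot c_i$ as $z\to c_i$. Hence $\hat V$ extends by reflection to a field, and by \eqref{eq:lift} this field represents $\A v$. Moreover $|\db\hat V|=|\db\hat u_i|\circ\zeta_i$ on $\Sigma_i$.

Let $\omega$ be a weight on $\HH$. The estimate \eqref{eq:main} was obtained by adding separate estimates on the strips of width $\pi$ and on $B$. Add these over all half-sectors, counting each $T_j$ once. Keeping only one of the negative terms, we get
\begin{equation}\label{eq:global}
\int_\HH|\db\hat V|^2\omega\le N(\db V)^2\int_\HH\omega-\frac1{20}\int_\Lambda|\tilde\mu|^2\omega ,
\end{equation}
where the last integral is taken in the coordinate $\zeta_1$. In particular $\|\A v\|\le\|v\|$.

{\bf Step 2: the last term is not small.} Normalise so that $\|v\|=1$ and $w_1=0$, and fix a closed disk $K\subset\HH$. There is a bounded $\nu$, supported in $K$, which represents $v$ and for which $\nu\bar z/z$ is purely imaginary. For otherwise, by \eqref{eq:cauchy}, some $q\ne0$ would have $z^2q$ real on $K$. Then $z^2q$ would be constant, hence zero.

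Let $\kappa$ be the $L^2(K)$ norm of $\im(\db V\,\bar z/z)$. Weights of total mass one are uniformly bounded on $K$, so for $0<t<1$
$$1\le N\big((1-t)\db V+t\nu\big)^2\le(1-t)^2N(\db V)^2+Ct\kappa+Ct^2,$$
with $C$ independent of $V$. Fixing a small $t$, we see that $\kappa$ is bounded away from zero once $N(\db V)$ is close to $1$. For such $V$ we get $\frac1{20}\int_\Lambda|\tilde\mu|^2\omega\ge c\,\omega(i)$, with $c>0$ independent of $V$ and $\omega$.

{\bf Step 3: strict inequality.} Let $\nu'$ be bounded, supported in $K$, and represent $\A v$. By convexity and \eqref{eq:global},
$$\int_\HH|(1-t)\db\hat V+t\nu'|^2\omega\le(1-t)N(\db V)^2\int_\HH\omega-\big((1-t)c-tC'\big)\,\omega(i),$$
with $C'$ independent of $V$ and $\omega$. Fix $t>0$ with $(1-t)c\ge tC'$ and let $N(\db V)\to1$. This gives $\|\A v\|^2\le1-t$.
\end{proof}

\section{Rigidity and transversality}

In this section all orders are at least $80$.

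\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
(1) The case $\#P_f=1$ follows by rescaling. Otherwise, let $\mathcal C$ be the connected manifold of increasing maps $\xi\colon P_f\to\R$ modulo increasing affine maps. Given $\xi$, take a map $f_\xi$ of the type of $f$ with critical values $\xi(f(c_i))$. For $x\in P_f$ let $\hat\xi(x)$ be the preimage of $\xi(f(x))$ under the branch of $f_\xi$ corresponding to $x$. This defines Thurston's pullback map $\mathcal T\colon\mathcal C\to\mathcal C$, $\xi\mapsto\hat\xi$, whose derivative is the transfer operator of $f_\xi$.

By Lemma~\ref{lem:norm} our norms define a path metric on $\mathcal C$. By Theorem~\ref{thm:contract}, $\mathcal T$ does not increase distances, and the fixed point given by $P_f$ is attracting. Its basin is open. The basin is also closed, because $\mathcal T$ does not increase distances. So $\mathcal T$ has no other fixed point.

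A combinatorial equivalence with $g$ is a fixed point of $\mathcal T$, hence is affine, and we may assume that it is the identity. Then $f$ and $g$ have the same critical values, so $g=f\circ\phi$ with $\phi$ affine and increasing. As $\phi$ fixes $P_f$ pointwise, $g=f$.

(2) In the normalised family, \eqref{eq:lift} defines an operator on $\R^{P_f}$. It sends $1$ to $0$ and $x$ to $x/d$, where $d=1+\sum(\ell_i-1)$, and it induces $\A$ on $E(P_f)$. So its spectral radius is less than one. Since $f$ is critically finite and has negative Schwarzian derivative, every cycle without critical points is repelling. By the corollary in \cite[\S2.4]{LSvS}, the inequality in (2) holds whenever such cycles in the critical orbits are repelling and the eigenvalues of the transfer operator lie in $\{|\rho|\le1,\ \rho\ne1\}$.
\end{proof}

We also need transversality when some critical orbits are infinite.

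\begin{prop}\label{prop:unfold}
Let $X$ be finite and $X'=X\cap f^{-1}(X)$. For every $\psi\in\R^{X'}$ there are a variation $\dot f$ and a function $v\in\R^X$ such that $v(c)=\dot c$ at each critical point $c\in X$ and
$$\dot f(x)+f'(x)v(x)-v(f(x))=\psi(x)\qquad(x\in X').$$
We may require $v$ to vanish at two given points of $X$.
\end{prop}

\begin{proof}
Let $Y=X\cup f(X)\cup f(\Crit(f))$. We claim that $v\mapsto v|X-\A v$ maps $E(Y)$ onto $E(X)$. If not, some functional $\lambda$ of norm one satisfies $\lambda(v|X)=\lambda(\A v)$ for all $v$. The norm of $E(X)$ is the quotient of that of $E(Y)$, so there is $v$ with $\|v\|=1=\lambda(v|X)$. This contradicts Theorem~\ref{thm:contract}. Since $\hat v$ can be changed by any affine function, every $\xi\in\R^X$ has the form $v|X-\hat v$ for some pair $(v,\dot f)$.

Choose a variation $\dot f_1$ with $\dot f_1(c)=\psi(c)$ at the critical points in $X'$. At critical points of $X$, let $\xi$ be their velocity under $\dot f_1$. At the other points of $X'$, let $\xi=(\psi-\dot f_1)/f'$. If $v|X-\hat v=\xi$, then $\dot f+\dot f_1$ and $v|X$ solve the problem. For the last statement, conjugate by affine maps.
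\end{proof}

\begin{coro}\label{cor:indep}
Let $Z=\Crit(f)\cup\{-1,1\}$. For each $z\in Z$ whose orbit returns to $Z$, let $f^k(z)=z'$ be the first return, and put $R_z(g)=g^k(z)-z'$ for $g$ near $f$. Here critical points move with $g$, and we consider only maps $g$ for which any critical points at $\pm1$ stay there. Then the differentials $dR_z$ at $f$ are linearly independent.
\end{coro}

\begin{proof}
Let $X$ consist of $Z$ and these orbit segments. Apply Proposition~\ref{prop:unfold} with $v(\pm1)=0$ and $\psi$ supported on $Z$. Then $\dot R_z=Df^{k-1}(f(z))\,\psi(z)$, and $Df^{k-1}(f(z))\neq0$.
\end{proof}

\part*{Part B: Monotonicity of entropy}

Throughout this part all $\ell_i\ge80$. For $f\in\PP_\ell$ put $w_i=f(a_i)$, $w_0=-\sigma$ and $w_{b+1}=(-1)^b\sigma$. The space $\PP_\ell$ is compact. By Lemma~\ref{lem:sides}, applied after merging equal consecutive $w_i$, the map $f\mapsto(w_1,\dots,w_b)$ is a homeomorphism onto the convex polytope
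$$\Delta=\{w\in I^b:\ (-1)^i\sigma\,(w_{i+1}-w_i)\ge0\text{ for }0\le i\le b\}.$$
We identify the two spaces. For odd $b$, one vertex of $\Delta$ is the constant map. Every other open face, including the interior, consists of power-law maps of a fixed type with all orders $\ge80$. Entropy is continuous on $\PP_\ell$, because it is continuous on $C^1$ interval maps with a bounded number of laps \cite{Mi}.

\section{Even integer orders}\label{sec:even}

In this section the $\ell_i$ are even integers, so our maps are polynomials. They form a proper face of the spaces treated in \cite{BvS,Ko}, and the theorems stated there do not cover it. We therefore give a proof.

\begin{prop}\label{prop:even}
If all $\ell_i$ are even, then the sets $\{h>h_0\}$ and $\{h<h_0\}$ in $\PP_\ell$ are connected.
\end{prop}

\subsection{Itineraries and strata}
Let $f$ be non-constant and $Z=\Crit(f)\cup\{-1,1\}$. The components of $I\setminus Z$ are the {\em branches}. The {\em itinerary} of a point lists the branches it visits, and ends with the first point of $Z$ that it hits, if there is one. Within an open face, itineraries carry the usual signed lexicographic order. If $y$ has a finite itinerary, then comparing itineraries decides whether $x<y$, $x=y$ or $x>y$.

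\begin{lemma}\label{lem:compare}
Let $f,g$ lie in the same open face. If $f(z)$ and $g(z)$ have the same itinerary for all $z\in Z$, then $h(f)=h(g)$. If this holds except at one local maximum (minimum) $c$, where the itinerary of $g(c)$ is larger (smaller), then $h(f)\le h(g)$.
\end{lemma}

\begin{proof}
A point with a finite itinerary has a preimage in the branch $(z,z')$ exactly when its itinerary lies strictly between those of $f(z)$ and $f(z')$. By induction on the length, every finite itinerary which occurs for $f$ occurs for $g$. The entropy is the growth rate of the number of such itineraries of length at most $n$ \cite{MSz}.
\end{proof}

Call a critical point $c$ {\em loose} if $f(c)\ne\pm1$. The dimension of the open face containing $f$ is the number of loose critical points. Let $k(c)\le\infty$ be the first return time of $c$ to $Z$, and say that $c$ {\em returns} if $k(c)<\infty$.

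Let $J$ be a set of returning loose critical points. Consider the maps in the face of $f$ for which each $c\in J$ has the same first return time and return point as for $f$. Let $M(f,J)$ be the component of this set containing $f$. By Corollary~\ref{cor:indep} it is a manifold without boundary, whose dimension is the number of loose critical points outside $J$. The itineraries of the images of the points of $J$ are constant on it.

\subsection{There are no closed strata with constant itineraries}
We use the following theorem \cite{KSvS,CvS}. If two real analytic interval maps without neutral cycles are conjugate by a homeomorphism which matches critical points and their orders, then they are quasisymmetrically conjugate.

\begin{lemma}\label{lem:noclosed}
If $M=M(f,J)$ is compact and has positive dimension, then for some map in $M$ a loose critical point outside $J$ returns.
\end{lemma}

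\begin{proof}
Suppose not. Then the itineraries of all critical values are constant on $M$.

{\bf Step 1.} {\em No map in $M$ has a cycle in $I$ with multiplier $0<|\rho|\le1$.} The argument is that of Epstein \cite{Ep}; see also \cite{Le}. Cycles through critical points persist over $M$ and are isolated. So for each $n$ the set of pairs $(f,p)\in M\times I$ with $f^n(p)=p$ and $0<|Df^n(p)|\le1$ is compact. If it is non-empty, choose a pair minimising $|Df^n(p)|$, and let $O$ be the cycle of $p$.

Let $X$ consist of $Z$, $O$ and the orbit segments of returning points, and let $Y=X\cup f(X)$. By Proposition~\ref{prop:unfold}, the deformations of $(f,X)$ which preserve the relations on $X$ form a manifold. After normalisation their maps lie in $M$, so the multiplier $\rho$ of $O$ is stationary on this manifold.

Let $V$ be a field which is holomorphic near $Y$. Choose $\dot f$ as in \eqref{eq:lift}, and put $\hat V=(V\circ f-\dot f)/f'$, which is now a field on the whole plane. If $\hat V=V$ on $X$, then $(\dot f,V|X)$ is tangent to our manifold, and
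$$0=\frac{\dot\rho}\rho=\sum_{x\in O}\frac{\dot f'(x)+f''(x)V(x)}{f'(x)}=\sum_{x\in O}\big(V'(x)-\hat V'(x)\big).$$
By linear algebra there is therefore a functional $\lambda(V)=\sum_OV'(x)+\sum_X\lambda_xV(x)$ with $\lambda(V)=\lambda(\hat V)$ for all pairs $(V,\dot f)$. Taking $V=0$ shows that $\lambda$ annihilates affine functions. So the quadratic differential
$$q(z)=\sum_{x\in O}\frac1{(z-x)^2}+\sum_{x\in X}\frac{\lambda_x}{z-x}$$
is integrable at infinity, and $\lambda(V)=-\frac1\pi\int_\C q\,\db V$. Since $\db\hat V=f^*\db V$, we get $f_*q=q$, and hence $|q|\le f_*|q|$.

As $|\rho|\le1$, there is a union $D$ of disks centred on $O$, with radii proportional to $r$, which $f$ maps into itself up to an error $O(r^2)$. Then
$$\int_{\C\setminus D}(f_*|q|-|q|)\le\int_{D\setminus f^{-1}(D)}|q|=O(r).$$
Letting $r\to0$, we see that the measure $|q|$ is invariant. This is impossible, since a small disk about infinity has finite measure and its preimage is strictly larger.

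{\bf Step 2.} {\em Every critical point attracted to a superattracting cycle lands on it.} Otherwise some non-returning critical point $c$ is attracted to such a cycle. Apply the quasiconformal deformation given by $z\mapsto z|z|^t$, $t\ge0$, in B\"ottcher coordinates at the cycle. This gives a path $f_t$ in $M$. For a fixed large $n$, the point $f_t^n(c)$ tends to the cycle as $t\to\infty$. So $c$ returns for any limit map, and limit maps lie in the compact set $M$. This is a contradiction.

{\bf Step 3.} Fix $f\in M$. The maps in $M$ have the same critical itineraries, no wandering intervals, and only repelling and superattracting cycles in $I$. So they are topologically conjugate to $f$ on $I$ \cite[Chapter II]{dMvS}, and therefore quasisymmetrically conjugate to it. By Step 2 and Sullivan's pullback argument, they are conjugate to $f$ by real-symmetric quasiconformal maps of $\C$ which are conformal on the Fatou set.

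Let $\mathcal B$ be the open unit ball in the space of real-symmetric $f$-invariant Beltrami coefficients supported on the Julia set. We have shown that the continuous map $\mathcal B\to M$, $\mu\mapsto f_\mu$, is onto. It is also injective. Indeed, a quasiconformal self-conjugacy which is increasing on $\R$ and conformal on the basin of infinity is the identity on that basin, hence on the Julia set. By invariance of domain and Baire's theorem, $\dim\mathcal B=\dim M$ and the map is a homeomorphism. But an open ball of positive dimension is not compact.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:even}}
Let $U$ be a component of $\{h>h_0\}$ or of $\{h<h_0\}$. Let $F$ be an open face of least dimension which meets $U$.

{\bf Claim.} {\em Maps in $F$ have no loose turning point.}

Suppose that $c$ is one. We begin with two observations. Let $f\in U\cap F$ and $M=M(f,J)$.

(i) A map in $U\cap(\overline M\setminus M)$ lies in $F$, by the choice of $F$. So for this map every point of $J$ returns no later than for $f$, and at least one returns earlier.

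(ii) Let $J$ contain all returning loose critical points of $f$, and let $\dim M>0$. Then $U$ contains either a map in $\overline M\setminus M$, or a map in $M$ with a further returning point. Indeed, suppose that $M$ contains a map with a further returning point, and join $f$ to it by a path in $M$. By Lemma~\ref{lem:compare}, entropy is constant up to the infimum of the times at which there is a further returning point. So some such time gives a map in $U$. If $M$ contains no such map, then entropy is constant on $\overline M$, and $\overline M\ne M$ by Lemma~\ref{lem:noclosed}.

Applying (i) and (ii) repeatedly, we find a map in $U\cap F$ all of whose critical points return. Now choose $f\in U\cap F$ so that the pair
$$\Big(\sum_{z\in Z\setminus\{c\}}k(z),\ k(c)\Big)$$
is lexicographically minimal. The first entry is finite. By (i) and (ii), so is the second.

Let $J$ consist of the loose critical points other than $c$, so that $M=M(f,J)$ is a curve. Let $\mathbf w$ be the itinerary of $f(c)$. The maps $g\in M$ which have a point $y(g)$ with itinerary $\mathbf w$ form an open subset of $M$. Let $\Gamma$ be its component containing $f$.

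If $g(c)=y(g)$, then $g$ is combinatorially equivalent to $f$, with $\pm1$ included in the marked sets. So $g=f$ by Theorem~\ref{thm:rigid}. By Corollary~\ref{cor:indep}, $g(c)-y(g)$ changes sign at $f$. Hence $\Gamma$ is an open arc. By Lemma~\ref{lem:compare}, $h\ge h(f)$ on one half of it and $h\le h(f)$ on the other. So the closure of one half lies in $U$. This closure contains a map $g\notin\Gamma$, and $g\in M$ by (i) and minimality.

The itinerary $\mathbf w$ does not occur for $g$. Let $y$ be a limit of points $y(g_n)$, where $g_n\in\Gamma$ and $g_n\to g$. The $g$-orbit of $y$ follows the closures of the branches listed in $\mathbf w$, but hits $Z$ early. Let $z$ be the last early hit; it is an endpoint of a branch $B$ listed in $\mathbf w$. The itinerary of $g(z)$ is then the part $\mathbf w'$ of $\mathbf w$ which follows this occurrence of $B$. For $f$, the point with itinerary $\mathbf w'$ lies in the interior of $f(B)$, so it is not $f(z)$. On $M$ the itineraries of the images of all points of $Z\setminus\{c\}$ are constant. Hence $z=c$, and $k(c)$ is smaller for $g$ than for $f$. This contradicts minimality and proves the Claim.

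Thus $U$ contains a map $f$ which is constant or has $n$ laps, each mapped onto $I$. Its entropy is $\log n$, where we put $n=1$ for the constant map. Along the segment in $\Delta$ from $f$ to the map with $b+1$ full laps, the sequence $w_0,\dots,w_{b+1}$ keeps its alternations between $-1$ and $1$, so $h\ge\log n$. Along the segment from $f$ to $(-\sigma,\dots,-\sigma)$ the number of laps does not increase, so $h\le\log n$. Hence every component of $\{h>h_0\}$ contains the first of these two vertices, and every component of $\{h<h_0\}$ contains the second. \qed

\section{Moving the orders: proof of Theorem~\ref{thm:milnor}}

Let $\ell(t)$, $0\le t\le1$, be a linear path from a vector of even integers $\ge80$ to $\ell$. Identify each $\PP_{\ell(t)}$ with $\Delta$, and write $h_t$ for its entropy function. Let $\Delta^\circ$ be the interior of $\Delta$.

\begin{prop}\label{prop:move}
For each $\eps>0$ there is a homeomorphism $\Phi$ of $\Delta^\circ$ with $|h_1\circ\Phi-h_0^{\rm ev}|\le\eps$, where $h_0^{\rm ev}$ denotes $h_t$ at $t=0$.
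\end{prop}

As in \cite{MTr}, we control entropy through periodic orbits of negative type. Let $N_k(f)$ be the number of fixed points of $f^k$ near which $f^k$ is decreasing.

\begin{lemma}\label{lem:zeta}
For each $\eps>0$ there is $n$ such that any two maps with $b$ turning points and the same $N_1,\dots,N_n$ have entropies within $\eps$ of each other.
\end{lemma}

\begin{proof}
We use the following facts from \cite{MT}. The kneading determinant $D_f$ is holomorphic in the unit disk, with local bounds depending only on $b$. It has no zeros in $|z|<e^{-h(f)}$, and it vanishes at $e^{-h(f)}$ if $h(f)>0$. Finally, $1/D_f(z)=\exp\sum_{k\ge1}(2N_k(f)-1)z^k/k$.

If the lemma fails, there are maps $f_n,g_n$ with $h(f_n)>h(g_n)+\eps$ whose determinants agree to order $n$. Along a subsequence both determinants converge to the same function $D$, with $D(0)=1$, and $e^{-h(f_n)}$ converges to a zero of $D$ in the unit disk. No zeros of $D_{g_n}$ approach this zero, contrary to Hurwitz's theorem.
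\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Fix $n$ as in Lemma~\ref{lem:zeta}. For each $i$, the {\em bone} of $a_i$ is the subset of $\Delta^\circ\times[0,1]$ where $a_i$ is periodic with period at most $n$. Put $a_0=-1$, $a_{b+1}=1$ and
$$\delta_j=a_j-a_{j-1},\qquad L_j=|w_j-w_{j-1}|,\qquad H=1+\max_{j}|\log L_j|+\max_{1\le i\le b}|\log(1-|w_i|)| .$$
The function $H$ is proper on $\Delta^\circ\times[0,1]$. We will construct a $C^1$ vector field on this set such that
\begin{equation}\label{eq:field}
\dot t=1,\qquad\text{the field is tangent to the bones},\qquad\frac{|\dot L_j|}{L_j},\ \frac{|\dot w_i|}{1-|w_i|}\le CH .
\end{equation}
These conditions are convex. By a partition of unity, it is enough to satisfy them near each point $(f_*,t_*)$ of the compact set $\Delta\times[0,1]$. If $f_*$ is constant, nearby maps are contractions with an endpoint fixed. There are then no bones nearby, and we take $\dot w=0$. So let $f_*$ be non-constant.

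{\bf Step 1: the bones near $f_*$.} For nearby maps, the points $a_0,\dots,a_{b+1}$ form clusters, one near each point $z$ of $Z(f_*)$. Call a gap {\em short} if it lies within a cluster. Choose a reference point $a(z)$ in each cluster, with $a(\pm1)=\pm1$.

Let $\Pi$ be the set of $z\in Z(f_*)\setminus\{\pm1\}$ which are periodic for $f_*$ with period at most $n$. Such a $z$ is superattracting, so it continues to a periodic point $p(z)$ of nearby maps, and there is no other periodic point of period at most $n$ near it. If an endpoint is superattracting for $f_*$, its continuation is the endpoint itself, which is not one of $a_1,\dots,a_b$ for maps in $\Delta^\circ$. So the bones near $(f_*,t_*)$ are exactly the sets $\{a_i=p(z)\}$, where $z\in\Pi$ and $a_i$ lies in the cluster of $z$.

{\bf Step 2: a linear system.} Let $Q=\{z\in Z(f_*):f_*(z)=\pm1\}$. We take $\dot t=1$ and impose the following conditions.
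\begin{enumerate}
\item[(a)] $\dot\delta_j=0$ for the short gaps in clusters of points outside $Q$.
\item[(b)] $\dot L_j/L_j=0$ for the short gaps in clusters of points of $Q$.
\item[(c)] $f(a(z))$ is stationary for $z\in Q$, and $p(z)-a(z)$ is stationary for $z\in\Pi$.
\end{enumerate}
As $\pm1\in Q$, condition (c) preserves the boundary conditions. Given (a), the unknowns are of two kinds. The {\em large} ones are $\dot A$, $\dot f(-1)$ and the $\dot a(z)$ for $z\ne\pm1$. The {\em small} ones are the $\dot\delta_j/\delta_j$ for the gaps in (b).

Let $(f,t)\to(f_*,t_*)$. In (c), the coefficients of the small unknowns tend to zero, and those of the large unknowns tend to the differentials $dR_z$, $z\in Q\cup\Pi$, of Corollary~\ref{cor:indep} for $f_*$. Here we use that $d(p(z)-z)=dR_{z'}$, where $z'$ is the critical point preceding $z$ on its cycle. These differentials are independent. In (b), all coefficients are bounded by \eqref{eq:sides}. The coefficients of the small unknowns in (b) differ by $o(1)$ from a block diagonal matrix, whose blocks are the derivatives in Lemma~\ref{lem:sides} for the individual clusters. These blocks have bounded inverses.

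So near $(f_*,t_*)$ the system has a uniformly bounded right inverse. Its inhomogeneous term comes from the change of the orders. It is $O(H)$, by the last estimate of Lemma~\ref{lem:sides} and because $L_j\le C\delta_j$. Hence the solution of least norm is $C^1$ and $O(H)$, and $\dot L_j/L_j=O(H)$ for all $j$. The $w_i$ which are close to $\pm1$ do not move, by (b) and (c). The differences $a_i-p(z)$ which define the bones do not move, by (a) and (c). This proves \eqref{eq:field}.

{\bf Step 3: the flow.} By \eqref{eq:field}, $|\dot H|\le CH$ along orbits. So the flow is defined for $0\le t\le1$, and its time-one map is a homeomorphism $\Phi$ of $\Delta^\circ$. By Step 1 and Corollary~\ref{cor:indep}, the bones are closed hypersurfaces, transverse to the slices $t=\text{const}$. The flow preserves them, so an orbit starting off the bones never meets them.

Along such an orbit no fixed point of $f^k$, $k\le n$, has zero derivative. Fixed points with negative derivative are simple, so $N_k$ is constant. By Lemma~\ref{lem:zeta}, the required estimate holds on a dense set, and hence everywhere.
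\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:milnor}]
A connected relatively open subset of a convex body has connected intersection with the interior. So by Proposition~\ref{prop:even}, the set of points of $\Delta^\circ$ at which the polynomial in $\PP_{\ell(0)}$ has entropy greater than $h_0-2\eps$ is connected. Let $K_\eps\subset\PP_\ell$ be the closure of its image under $\Phi$. It is compact and connected, and
$$\{h\ge h_0\}\subset K_\eps\subset\{h\ge h_0-3\eps\}.$$
Letting $\eps\to0$ shows that $\{h\ge h_0\}$ is connected. The same argument applies to $\{h\le h_0\}$. These two closed connected sets cover the convex set $\Delta$, which is unicoherent. So their intersection is connected.
\end{proof}

\part*{Part C: Orders close to one}

\section{Failure of rigidity: proof of Theorem~\ref{thm:small}}

Let $\ell=1+e$, $n\ge3$ and $0<r<1$. By Lemma~\ref{lem:sides} there is a unique power-law map $f_r$ with turning points $c_{-n}<\dots<c_{-1}<c_1<\dots<c_n$, all of order $\ell$, such that $c_{-1}=-r$, $c_1=1-r$ and
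\begin{align*}
(f_r(c_1),f_r(c_2),f_r(c_3),\dots)&=(1-r,\ -r,\ 0,\ -r,\ 0,\dots),\\
(f_r(c_{-1}),f_r(c_{-2}),f_r(c_{-3}),\dots)&=(-r,\ 1-r,\ 0,\ 1-r,\ 0,\dots).
\end{align*}
The maps $f_r$ with $f_r(0)=0$ are critically finite and combinatorially equivalent to one another. By symmetry, $f_{1/2}$ is one of them. It is enough to find another with $r<1/2$.

Let $e\to0$ with $n$ and $r$ fixed. By the last estimate of Lemma~\ref{lem:sides}, $A\to1$, and the distance between consecutive turning points tends to the distance between their values. So for $j\ge2$
$$c_j\to2-r+(j-2)r,\qquad c_{-j}\to-1-r-(j-2)(1-r).$$
Now $f_r(0)=0$ exactly when the means of $f_r'$ over $[0,1-r]$ and over $[-r,0]$ agree. The first mean minus the second equals $e\,(\phi(r)+o(1))$. Here $\phi(r)$ is the same difference of means for $\sum_j\log|x-c_j|$, with the $c_j$ at their limit positions.

For large $j$, the points $c_j$ and $c_{-j}$ together contribute
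$$\frac1{2j}\Big(\frac1{1-r}-\frac1r\Big)+O(j^{-2})$$
to $\phi(r)$. So $\phi(1/3)=-\frac34\log n+O(1)$, and we fix $n$ with $\phi(1/3)<0$. As $r\to0$, the contribution of $c_{-1}$ tends to $+\infty$ and the others stay bounded. So $\phi(r_0)>0$ for some $r_0<1/3$. For all small $e$, the intermediate value theorem now gives $r\in(r_0,1/3)$ with $f_r(0)=0$. \qed

\end{document}
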